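\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\uL}{\underline L}
\newcommand{\uchi}{\underline\chi}

\title[The Penrose inequality for null shells]
{The Penrose inequality for null shells and principal null hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Gibbons--Penrose inequality for collapsing null shells in
Minkowski space. The result holds for every closed null convex
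submanifold of codimension two and dimension at least two, and equality
occurs only for round spheres. In four-dimensional spacetimes obeying
the dominant energy condition, we also prove the null Penrose
inequality, with charge, whenever the generators of the null
hypersurface are principal null directions and no matter crosses it.
The shear may be arbitrarily large. Both results come from a sharp
inequality for positive symmetric tensors on the sphere, which is
obtained by comparing a flux identity with a contact-set estimate.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, and let $S$ be a smooth closed connected $n$-dimensional
spacelike submanifold immersed in Minkowski space $\mathbb R^{n+1,1}$.
Denote its induced metric by $\gamma$. Fix an inertial time $t$ and put
$\xi=\partial_t$. Suppose that $S$ carries past-directed null normal
fields $L$ and $\uL$, normalized by $\langle L,\xi\rangle=1$ and
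$\langle L,\uL\rangle=-2$. For tangent vectors $X,Y$, set
\begin{equation}\label{eq:null-forms}
\begin{aligned}
 \chi(X,Y)&=\langle D_XL,Y\rangle,&\qquad \theta&=\tr_\gamma\chi,\\
 \uchi(X,Y)&=\langle D_X\uL,Y\rangle,&\qquad \theta_+&=-\tr_\gamma\uchi .
\end{aligned}
\end{equation}
We call $S$ \emph{null convex} if
\begin{equation}\label{eq:null-convex}
                     \chi\geq0\qquad\text{on }S.
\end{equation}
This says exactly that the light rays issuing from $S$ in the direction
$L$ have no focal points. The function $\theta_+$ is then the expansion
in the future outgoing direction $-\uL$. On a round sphere of radius
$R$ in $\{t=0\}$, with $L$ pointing outward, $\theta=\theta_+=n/R$.

In 1973 Penrose \cite{Penrose} proposed the following test of cosmic
censorship. Let a shell of null dust fall in from infinity along these
rays, leaving flat space inside, and choose its density so that $S$ is
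marginally trapped as seen from outside. The energy of the shell is
then $(2n\omega_n)^{-1}\int_S\theta_+\,dA$, where $\omega_n=|\Sph^n|$.
If a black hole forms, this energy should be at least the mass of the
Schwarzschild black hole whose horizon has area $|S|$. The resulting
conjecture is known as the Gibbons--Penrose inequality. Our first
theorem proves it.

\begin{theorem}[The Gibbons--Penrose inequality]\label{thm:shell}
If $S\subset\mathbb R^{n+1,1}$ is null convex, then
\begin{equation}\label{eq:shell}
 \int_S\theta_+\,dA\geq n\,\omega_n^{1/n}|S|^{(n-1)/n}.
\end{equation}
More precisely, $\theta\geq0$ and
\begin{equation}\label{eq:shell-remainder}
 \int_S\theta_+\,dA-n\,\omega_n^{1/n}|S|^{(n-1)/n}
 \geq\frac13\int_S\theta\,|dt|_\gamma^2\,dA .
\end{equation}
Equality holds in \eqref{eq:shell} if and only if $S$ is a round sphere
in a hyperplane $\{t=\mathrm{const}\}$.
\end{theorem}

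\begin{corollary}[The mass of a shell]\label{cor:mass}
If $S$ is null convex, the energy-momentum vector
$P=-(2n\omega_n)^{-1}\int_S\theta_+L\,dA$ is future timelike, and
\[
 \sqrt{-\langle P,P\rangle}\geq
 \frac12\left(\frac{|S|}{\omega_n}\right)^{(n-1)/n}.
\]
Equality holds if and only if $S$ is a round sphere in a spacelike
hyperplane.
\end{corollary}

The second theorem concerns curved spacetimes. Let $M$ be a smooth
four-dimensional spacetime with curvature tensor $\bar R$ and Einstein
tensor $G$. We assume the dominant energy condition: $G(U,V)\geq0$ for
all future causal vectors $U,V$. Let $S\subset M$ be a spacelike
two-sphere with a past-directed null normal $L$. Suppose that
$(s,x)\mapsto\exp_x(sL)$ embeds $[0,\infty)\times S$ as a null
hypersurface $\mathcal N$, and extend $L$ by $L=\partial_s$. Each level
set $S_s$ has a metric $\gamma_s$, a second null normal $\uL$ with
$\langle L,\uL\rangle=-2$, the quantities \eqref{eq:null-forms}, and a
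torsion one-form $\zeta(X)=\frac12\langle D_XL,\uL\rangle$. We impose
the usual behavior at null infinity:
\begin{equation}\label{eq:asymptotics}
 s^{-2}\gamma_s\longrightarrow g,\qquad
 \theta_+=\frac2s+O(s^{-2})\qquad\text{uniformly as }s\to\infty,
\end{equation}
where $g$ is a metric of Gauss curvature one. The Bondi energy is the
limit of the Hawking energies,
\begin{equation}\label{eq:Bondi}
 E=\lim_{s\to\infty}\sqrt{\frac{|S_s|}{16\pi}}
 \left(1-\frac1{16\pi}\int_{S_s}\theta\,\theta_+\,dA\right).
\end{equation}
We say that $\mathcal N$ is \emph{principal} if
\begin{equation}\label{eq:principal}
 \langle\bar R(X,L)L,Y\rangle=0
 \qquad\text{for all }X,Y\text{ tangent to }\mathcal N.
\end{equation}
Equivalently, $G(L,L)=0$ and $L$ is a principal null direction of the
Weyl tensor. Null hypersurfaces of Minkowski space are principal, and
so are shear-free null hypersurfaces of vacuum spacetimes.

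\begin{theorem}[The null Penrose inequality]\label{thm:null}
Let $M$ satisfy the dominant energy condition, and let $\mathcal N$ be
principal and satisfy \eqref{eq:asymptotics}. Then the limit
\eqref{eq:Bondi} exists, and
\begin{equation}\label{eq:null-general}
 16\pi E+\int_S\theta_+\,dA\geq\sqrt{16\pi|S|}.
\end{equation}
Suppose in addition that $\theta_+\leq0$ on $S$.
\begin{enumerate}
\item One has $|S|\leq16\pi E^2$. If equality holds, then along
$\mathcal N$
\[
 \gamma_s=(s+2E)^2g,\qquad \zeta=0,\qquad
 \theta_+=\frac{2s}{(s+2E)^2},\qquad G(L,\cdot)=0.
\]
These are the data of a spherically symmetric null hypersurface issuing
from the Schwarzschild horizon.
\item Let $q\in\mathbb R$, and let $\mathsf e$ be a continuous function
on $\mathcal N$ such that $G(L,\uL)\geq2\mathsf e^2$ and
$\int_{S_s}\mathsf e\,dA=4\pi q$ for all $s$. Then $E\geq|q|$ and
\begin{equation}\label{eq:charged}
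 \sqrt{\frac{|S|}{4\pi}}\leq E+\sqrt{E^2-q^2}.
\end{equation}
\end{enumerate}
\end{theorem}

In part (2), $\mathsf e$ represents the normal component of an electric
field with total charge $q$. The condition $\theta_+\leq0$ is unchanged
when $L$ is rescaled. Parts (1) and (2) therefore hold in every Bondi
frame, and so also with the Bondi mass in place of $E$.

Both theorems are deduced from the following estimate. Here $g$ is the
round metric of $\Sph^n$, with volume element $d\mu$.

\begin{theorem}[The tensor inequality]\label{thm:tensor}
Let $n\geq2$, let $T$ be a smooth positive definite symmetric
two-tensor on $\Sph^n$, and put $Q=3(\tr T)g-2T$. Then
\begin{equation}\label{eq:tensor}
 \int_{\Sph^n}\bigl\{\tr T+2\,Q^{-1}(\dv T,\dv T)\bigr\}\,d\mu
 \geq n\,\omega_n^{1/n}
 \left(\int_{\Sph^n}(\det T)^{\frac1{n-1}}\,d\mu\right)^{\frac{n-1}n}.
\end{equation}
Equality holds if and only if $T$ is a constant multiple of $g$.
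\end{theorem}

\begin{remark}[Optimality of the gradient term]\label{rem:optimal}
For $n=2$ and $T=f^2g$, inequality \eqref{eq:tensor} reads
\[
 \int_{\Sph^2}\bigl(f^2+|\nabla f|^2\bigr)\,d\mu
 \geq\left(4\pi\int_{\Sph^2}f^4\,d\mu\right)^{1/2}.
\]
This is the sharp Sobolev inequality of Beckner \cite{Beckner} with
exponent four. Taking $f=1+\varepsilon x_1$ and comparing the terms of
order $\varepsilon^2$ shows that the coefficient $2$ in
\eqref{eq:tensor} cannot be lowered when $n=2$. The proof of
Theorem~\ref{thm:null} uses this exact value.
\end{remark}

\begin{remark}[Further questions]\label{rem:further}
We do not prove the null Penrose inequality without
\eqref{eq:principal}. In particular, the inequality conjectured by
Brendle and Wang \cite{BrendleWang} for shells in a Schwarzschild
background of positive mass is not settled here. Condition
\eqref{eq:principal} is what allows one tensor on $\Sph^2$ to encode
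all the metrics $\gamma_s$.
\end{remark}

When $S$ lies in a hyperplane $\{t=\mathrm{const}\}$, inequality
\eqref{eq:shell} is the Minkowski inequality for convex hypersurfaces.
When $S$ lies in a light cone, Tod \cite{Tod} deduced it from a Sobolev
inequality. Gibbons \cite{Gibbons} proposed a general proof in which
$S$ is projected to a hyperplane and the Minkowski inequality for
mean-convex hypersurfaces is applied. The projection step was later
found to be incorrect; see Mars \cite{Mars} and Mars and Soria
\cite{MarsSoria12}. The mean-convex Minkowski inequality in
$\mathbb R^3$ has recently been proved by Li and Li \cite{LiLi}, who
also work on the sphere of normal directions; see also
\cite{SharpTotal,MeanWidth}. This does not repair the projection step.

Mars and Soria \cite{MarsSoria12} rewrote \eqref{eq:shell} as an
inequality for two functions on the sphere, and verified it for $n=2$
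when these functions satisfy an additional inequality. The case in
which $S$ has a convex projection to $\{t=0\}$ was treated by Wang
\cite{Wang} and Brendle and Wang \cite{BrendleWang}; see also
\cite{MarsSoria14}. To our knowledge, the general case has remained
open in every dimension, including the case $n=2$ considered by
Penrose.

In curved spacetimes, the time-symmetric Penrose inequality is due to
Huisken and Ilmanen \cite{HI} and Bray \cite{Bray}. The approach along
null hypersurfaces goes back to Ludvigsen and Vickers \cite{LV} and
Bergqvist \cite{Bergqvist}. Their argument needs an affine foliation
that is round at infinity and also satisfies a condition at the next
order; in general the two requirements are incompatible
\cite{Mars,MarsSoria16}. Sauter \cite{Sauter} proved the inequality for
shear-free null hypersurfaces, Alexakis \cite{Alexakis} for vacuum
perturbations of Schwarzschild, and Roesch \cite{Roesch} under
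convexity assumptions on a foliation. Theorem~\ref{thm:null} contains
the shear-free vacuum case, and it requires neither smallness nor a
special foliation.

Our method resembles an argument in Qiu's recent work on the graph scalar
curvature equation \cite[Section~7]{Qiu}. There a Neumann problem is
solvable for exactly one constant $\lambda$. A flux identity bounds
$\lambda$ from one side. The contact set, mapped by a radial
normalization of the gradient, bounds it from the other side.
Eliminating $\lambda$ gives a sharp geometric inequality with an
explicit remainder. We carry out a similar scheme on the sphere of null
directions, for an equation whose coefficients form a Newton
transformation. The equation is linear and there is no boundary, so the
second-derivative estimates of \cite{Qiu} are not needed.

Contact-set proofs of isoperimetric inequalities were introduced by
Cabr\'e \cite{Cabre08}. Contact sets for a Riemannian cost appear in
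Cabr\'e \cite{Cabre97}, McCann \cite{McCann}, and Brendle
\cite{Brendle23}. We borrow from Brendle \cite{Brendle21} the device of
putting the first-order error into the right-hand side of the equation.
Estimates of $\int(\det T)^{1/(n-1)}$ in terms of $\dv T$ were
introduced in Euclidean space by Serre \cite{Serre}.

The main difficulty is that the Newton transformation is no longer
divergence free when $t$ is not constant on $S$. Its divergence must be
absorbed with no loss in the leading constant. We touch the solution
from below by the functions $2|x+y|$, $y\in\Sph^n$. For $n=2$ the
associated normalization of the gradient is the inverse of Lambert's
equal-area projection. The Hessian of $-2|x+y|$ is smaller than the
metric by a definite quadratic amount, and this gain absorbs the
divergence. In a curved spacetime the divergence is arbitrary, but the
Codazzi equation forces it to generate torsion. A one-dimensional
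estimate along each generator shows that the torsion contributes at
least the gradient term of \eqref{eq:tensor} to the Bondi energy.

Section~\ref{sec:prelim} records the structure equations and the
description of $S$ by its Gauss map. Theorem~\ref{thm:tensor} is proved
in Section~\ref{sec:tensor}, Theorem~\ref{thm:shell} and
Corollary~\ref{cor:mass} in Section~\ref{sec:shell}, and
Theorem~\ref{thm:null} in Section~\ref{sec:null}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and structure equations}

The spacetime connection is $D$, and
\[
 \bar R(X,Y)Z=D_XD_YZ-D_YD_XZ-D_{[X,Y]}Z,\qquad
 \operatorname{Ric}(Y,Z)=\tr\bigl(X\mapsto\bar R(X,Y)Z\bigr).
\]
The symbols $\nabla$, $\dv$, $\tr$, and $\det$ refer to the round
metric $g$ unless another metric is indicated. We regard $\chi$ and
$\uchi$ as endomorphisms by means of the induced metric. Tensors on the
sections $S_s$ are transferred to $S$ along the generators.

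The next lemma is standard. We include the computation to fix the
signs.

\begin{lemma}\label{lem:structure}
Let $K$ be the Gauss curvature of $\gamma=\gamma_s$. Along a null
hypersurface of a four-dimensional spacetime, with $L=\partial_s$
geodesic,
\begin{align}
 \partial_s\zeta+\theta\zeta
 &=\dv_\gamma\chi-d\theta-G(L,\cdot),\label{eq:Codazzi}\\
 \partial_s\theta_++\theta\,\theta_+
 &=2K+2\dv_\gamma\zeta-2|\zeta|_\gamma^2-G(L,\uL).\label{eq:cross}
\end{align}
\end{lemma}

\begin{proof}
Let $X$ be tangent to the sections, with $[L,X]=0$, and let
$\zeta^\sharp$ be the vector dual to $\zeta$. Then
\[
 D_LX=D_XL=\chi X-\zeta(X)L,\qquad
 D_X\uL=\uchi X+\zeta(X)\uL,\qquad
 D_L\uL=-2\zeta^\sharp.
\]
Differentiate the definitions of $\zeta$ and $\uchi$ along $L$ and use
$\partial_s\gamma=2\chi$. With $e_1,e_2$ orthonormal for $\gamma$, this
gives
\begin{align*}
 (\partial_s\zeta)(X)
 &=\tfrac12\langle\bar R(L,X)L,\uL\rangle-\chi(X,\zeta^\sharp),\\
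 -\partial_s\theta_+
 &=\sum_a\langle\bar R(L,e_a)\uL,e_a\rangle
   -2\dv_\gamma\zeta+2|\zeta|_\gamma^2-\langle\chi,\uchi\rangle_\gamma .
\end{align*}
The traced Codazzi and Gauss equations of $S_s$ are
\begin{align*}
 \tfrac12\langle\bar R(L,X)L,\uL\rangle
 &=(\dv_\gamma\chi-d\theta-\theta\zeta)(X)+\chi(X,\zeta^\sharp)-G(L,X),\\
 \sum_a\langle\bar R(L,e_a)\uL,e_a\rangle
 &=G(L,\uL)-2K+\theta\,\theta_++\langle\chi,\uchi\rangle_\gamma .
\end{align*}
Substitution yields \eqref{eq:Codazzi} and \eqref{eq:cross}.
\end{proof}

\subsection{Null convex submanifolds of Minkowski space}

Write the immersion as $F=(t,z)$, with $z\colon S\to\mathbb R^{n+1}$,
and write $L=(-1,\nu)$. The map $\nu\colon S\to\Sph^n$ is the Gauss
map. Since $L$ is normal, $dt+\nu\cdot dz=0$. The
$\mathbb R^{n+1}$-valued one-form
\begin{equation}\label{eq:eta}
                       \eta=dz+\nu\,dt
\end{equation}
therefore takes values in $\nu^\perp$, and
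$|\eta|^2=|dz|^2-dt^2=\gamma$. Thus $\eta$ maps each tangent space of
$S$ isometrically onto $T_\nu\Sph^n$. From
$\chi(X,Y)=d\nu(X)\cdot\eta(Y)$ we obtain
\begin{equation}\label{eq:Weingarten}
                       d\nu=\eta\circ\chi .
\end{equation}

\begin{lemma}[Flux identity]\label{lem:flux}
One has
\begin{equation}\label{eq:flux}
 \int_S\theta_+\,dA=\int_S\theta\,\bigl(1+|dt|_\gamma^2\bigr)\,dA .
\end{equation}
\end{lemma}

\begin{proof}
The tangential part of $\xi$ is $-\operatorname{grad}_\gamma t$. The
relations $\langle\xi,L\rangle=1$ and $\langle\xi,\xi\rangle=-1$
determine its normal part:
\[
 \xi=-\operatorname{grad}_\gamma t
     -\tfrac12\bigl(1+|dt|_\gamma^2\bigr)L-\tfrac12\uL .
\]
Since $\xi$ is parallel, its divergence along $S$ vanishes. Hence
$\theta_+=\theta(1+|dt|_\gamma^2)+2\Delta_\gamma t$, and we integrate.
\end{proof}

Suppose that $\chi>0$. By \eqref{eq:Weingarten}, $\nu$ is a covering
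map, and hence a diffeomorphism because $n\geq2$. We use it to identify
$S$ with $\Sph^n$. Then $\eta$ becomes an endomorphism field $B$ of
$T\Sph^n$. It equals $\eta\chi^{-1}\eta^{-1}$, so it is symmetric and
positive definite. If $k_1,\dots,k_n$ are the eigenvalues of $B^{-1}$,
then
\begin{equation}\label{eq:Gauss-param}
 \gamma=g(B\,\cdot,B\,\cdot),\qquad dA=\det B\,d\mu,\qquad
 \theta=\sum_ik_i .
\end{equation}
This is the parametrization used in \cite{MarsSoria12}, where $B$ is
expressed through a support function.

\begin{lemma}\label{lem:Newton}
Suppose that $\chi>0$, and let $T=(\det B)B^{-1}$ be the Newton
transformation of $B$ of order $n-1$. Then
\begin{equation}\label{eq:Newton-algebra}
 \tr T=\theta\det B,\qquad (\det T)^{\frac1{n-1}}=\det B .
\end{equation}
In a $g$-orthonormal frame that diagonalizes $B$ at a given point,
\begin{equation}\label{eq:Newton-divergence}
 (\dv T)_j=-(\det B)\,(\theta-k_j)\,k_jt_j,
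 \qquad |dt|_\gamma^2=\sum_jk_j^2t_j^2,
\end{equation}
where $t_j=\nabla_jt$.
\end{lemma}

\begin{proof}
Only the formula for $\dv T$ requires a computation. By \eqref{eq:eta},
$d\eta=d\nu\wedge dt$, and $\nu$ is now the inclusion of $\Sph^n$. The
tangential part of this identity is
\[
 \nabla_iB_{jl}-\nabla_jB_{il}=t_j\delta_{il}-t_i\delta_{jl}.
\]
In particular, $\nabla_jB_{ii}-\nabla_iB_{ij}=-t_j$ for $i\neq j$.
Differentiating $T=(\det B)B^{-1}$ gives
\[
 (\dv T)_j
 =(\det B)\,k_j\sum_ik_i\bigl(\nabla_jB_{ii}-\nabla_iB_{ij}\bigr)
 =-(\det B)\,k_jt_j\sum_{i\neq j}k_i . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:approximation}
Every null convex immersion $F$, together with its normal $L$, is a
smooth limit of immersions with $\chi>0$.
\end{lemma}

\begin{proof}
Put $s=t-\min_St\geq0$ and $\hat z=z+s\nu$. By \eqref{eq:eta} and
\eqref{eq:Weingarten}, $d\hat z=\eta(I+s\chi)$. Thus $\hat z$ is an
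immersion into $\mathbb R^{n+1}$, with unit normal $\nu$ and shape
operator $h=\chi(I+s\chi)^{-1}\geq0$.

For small $\delta>0$, the map $\Psi(p,r)=\hat z(p)+r\nu(p)$ is a local
diffeomorphism on $S\times(-\delta,\delta)$. In the pulled-back flat
metric, the Hessian of $r$ is nonnegative because $h\geq0$. The
function $r+\varepsilon|\Psi|^2$ therefore has positive definite
Hessian. For small $\varepsilon>0$ its zero set is a graph over $S$.
This gives immersions $\hat z_\varepsilon\to\hat z$ with normals
$\nu_\varepsilon\to\nu$ and shape operators $h_\varepsilon>0$.

Define $F_\varepsilon=(t,\hat z_\varepsilon-s\nu_\varepsilon)$ and
$L_\varepsilon=(-1,\nu_\varepsilon)$. Then $F_\varepsilon\to F$
smoothly. Since $ds=dt$, the field $L_\varepsilon$ is normal to
$F_\varepsilon$, and
$\eta_\varepsilon=d\hat z_\varepsilon\,(I-sh_\varepsilon)$. Hence
$\chi_\varepsilon=(I-sh_\varepsilon)^{-1}h_\varepsilon$. This is
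positive for small $\varepsilon$, because
$I-sh_\varepsilon\to(I+s\chi)^{-1}$.
\end{proof}

\section{The tensor inequality}\label{sec:tensor}

\subsection{A normalized gradient map}

View $\Sph^n$ as the unit sphere of $\mathbb R^{n+1}$, and let
$u\in C^\infty(\Sph^n)$. On the open set $\{|\nabla u|<2\}$, put
\begin{equation}\label{eq:gradient-map}
 p=\nabla u,\qquad c=\sqrt{1-\tfrac14|p|^2}\in(0,1],\qquad
 \Phi(x)=(2c^2-1)x+c\,p ,
\end{equation}
and
\begin{equation}\label{eq:A}
 H=\left(2c-\frac1c\right)g+\frac{p\otimes p}{4c},\qquad
 A=\nabla^2u+H .
\end{equation}
Define the contact set $\mathcal C$ to consist of the points at which
$x\mapsto u(x)-2|x+y|$ attains its minimum over $\Sph^n$ for some
$y\in\Sph^n$. It is compact.

\begin{lemma}\label{lem:contact}
The set $\mathcal C$ lies in $\{|\nabla u|<2\}$, and
$\Phi(\mathcal C)=\Sph^n$. On $\mathcal C$,
\begin{equation}\label{eq:Jacobian}
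 A\geq0,\qquad |\det d\Phi|=c^{\,n-2}\det A\leq\det A .
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $a$, let $P_a$ be the orthogonal projection onto
$a^\perp$. Put $\varphi(x,y)=-2|x+y|$. If $x\neq-y$, let
$w=(x+y)/|x+y|$. Then $w\cdot x=w\cdot y=\frac12|x+y|>0$, and the
derivatives of $\varphi$ on the sphere are
\begin{equation}\label{eq:cost-derivatives}
\begin{gathered}
 \nabla_x\varphi=-2P_xw,\qquad
 \partial_y\nabla_x\varphi=-\frac{P_xP_w}{w\cdot x},\\
 \nabla_x^2\varphi
 =2(w\cdot x)g-\frac{g-P_xw\otimes P_xw}{w\cdot x}.
\end{gathered}
\end{equation}

Fix $y$, and let $x$ minimize $u+\varphi(\cdot,y)$. Along a unit-speed
geodesic through $-y$, the function $\varphi(\cdot,y)$ equals
$-4|\sin(\tau/2)|$, where $\tau$ is the arc length from $-y$. Since $u$
is smooth, $-y$ is not a local minimum point. Thus $x\neq-y$, and the
first derivative condition gives $p=2P_xw$. It follows that $|p|<2$,
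that $w\cdot x=c$, and that
\[
                 w=cx+\tfrac12p,\qquad y=2cw-x=\Phi(x).
\]
This proves the first two assertions. By \eqref{eq:cost-derivatives},
$\nabla_x^2\varphi=H$ at $(x,y)$, so the second derivative condition is
$A\geq0$.

At any point with $|p|<2$, the vector $w=cx+\frac12p$ has length one,
$\Phi(x)=2cw-x$ has length one, and $x+\Phi(x)=2cw$. Hence
\[
                 \nabla u(x)+(\nabla_x\varphi)(x,\Phi(x))=0
\]
throughout $\{|\nabla u|<2\}$. Differentiating this identity, we find
\[
                 A=\frac1c\,P_xP_w\,d\Phi .
\]
The orthogonal projection from $b^\perp$ to $a^\perp$, for unit vectors
$a,b$, has determinant of absolute value $|a\cdot b|$. Each of the maps
$P_w\colon\Phi(x)^\perp\to w^\perp$ and
$P_x\colon w^\perp\to x^\perp$ thus contributes a factor $c$. Therefore
$|\det A|=c^{2-n}|\det d\Phi|$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem:gain}
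If $|p|<2$, then
\begin{equation}\label{eq:gain}
 H\leq g-\tfrac18\bigl(3|p|^2g-2\,p\otimes p\bigr).
\end{equation}
The difference of the two sides is positive definite unless $p=0$.
\end{lemma}

\begin{proof}
For $p=0$ both sides equal $g$. Let $p\neq0$, and recall that
$|p|^2=4(1-c^2)$. In the direction of $p$, the eigenvalue of $H$ is
$c$, and the difference of the two sides is
\[
 1-c-\tfrac12(1-c^2)=\tfrac12(1-c)^2 .
\]
On $p^\perp$ the difference is
\[
 1-2c+\frac1c-\frac32(1-c^2)=\frac{(1-c)^2(3c+2)}{2c}.
\]
Both numbers are positive for $0<c<1$.
\end{proof}

\subsection{The two-sided estimate}

Let $T$ and $Q$ be as in Theorem~\ref{thm:tensor}. Since
$T\leq(\tr T)g$, the tensor $Q$ is positive definite. Set
\[
 V=\dv T,\qquad \rho=(\det T)^{\frac1{n-1}},\qquad
 \mathcal F=\tr T+2\,Q^{-1}(V,V),
\]
and consider the equation
\begin{equation}\label{eq:PDE}
 \dv(T\nabla u)=n\lambda\rho-\mathcal F\qquad\text{on }\Sph^n .
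\end{equation}
The operator on the left is elliptic and self-adjoint, and its kernel
consists of the constants. Thus \eqref{eq:PDE} has a smooth solution
precisely when the total flux vanishes, that is, when
\begin{equation}\label{eq:lambda-flux}
 n\lambda\int_{\Sph^n}\rho\,d\mu=\int_{\Sph^n}\mathcal F\,d\mu .
\end{equation}
Fix this value of $\lambda$, which is positive, and a solution $u$.

\begin{proposition}\label{prop:lambda}
The constant $\lambda$ satisfies
\begin{equation}\label{eq:lambda-contact}
                 \omega_n\leq\lambda^n\int_{\Sph^n}\rho\,d\mu .
\end{equation}
If equality holds, then $T$ is a constant multiple of $g$.
\end{proposition}

\begin{proof}
Work at a point of $\mathcal C$. Completing the square gives
\begin{equation}\label{eq:square}
 -V\cdot p\leq2\,Q^{-1}(V,V)+\tfrac18Q(p,p),
\end{equation}
with equality only if $Qp=-4V$. By \eqref{eq:PDE},
\[
 T^{ij}\nabla_i\nabla_ju
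 =n\lambda\rho-\mathcal F-V\cdot p
 \leq n\lambda\rho-\tr T+\tfrac18Q(p,p).
\]
On the other hand, contracting \eqref{eq:gain} with $T$ gives
\begin{equation}\label{eq:gain-contracted}
 T^{ij}H_{ij}\leq\tr T-\tfrac18Q(p,p).
\end{equation}
Adding the last two inequalities, we obtain
$T^{ij}A_{ij}\leq n\lambda\rho$. Since $A\geq0$ and $T>0$, the
arithmetic-geometric mean inequality yields
\begin{equation}\label{eq:AMGM}
 \rho^{n-1}\det A=\det T\,\det A
 \leq\left(\frac{T^{ij}A_{ij}}n\right)^n\leq\lambda^n\rho^n .
\end{equation}
Thus $\det A\leq\lambda^n\rho$ on $\mathcal C$. Lemma~\ref{lem:contact}
and the area formula now give
\[
 \omega_n\leq\int_{\mathcal C}|\det d\Phi|\,d\mu
 \leq\int_{\mathcal C}\det A\,d\mu
 \leq\lambda^n\int_{\mathcal C}\rho\,d\mu
 \leq\lambda^n\int_{\Sph^n}\rho\,d\mu .
\]

Suppose that equality holds. The compact set $\mathcal C$ then has full
measure, so $\mathcal C=\Sph^n$, and $\det A=\lambda^n\rho$ everywhere.
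Consequently \eqref{eq:square}, \eqref{eq:gain-contracted}, and
\eqref{eq:AMGM} are all equalities. By Lemma~\ref{lem:gain},
$p\equiv0$, and hence $A=g$. Equality in \eqref{eq:square} gives $V=0$,
and equality in \eqref{eq:AMGM} gives $T=fg$ for a function $f$.
Finally, $df=V=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Eliminating $\lambda$ between \eqref{eq:lambda-flux} and
\eqref{eq:lambda-contact} gives \eqref{eq:tensor}. Equality forces $T$
to be a constant multiple of $g$ by Proposition~\ref{prop:lambda}.
Conversely, for $T=bg$ with $b$ constant, both sides equal
$nb\,\omega_n$.
\end{proof}

\section{Proof of the Gibbons--Penrose inequality}\label{sec:shell}

\begin{proof}[Proof of Theorem~\ref{thm:shell}]
Assume first that $\chi>0$, and let $T$ be the tensor of
Lemma~\ref{lem:Newton}. In a frame diagonalizing $B$, the eigenvalues
of $Q$ are $(3\theta-2k_j)\det B$. By \eqref{eq:Newton-divergence} and
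the inequalities $3\theta-2k_j\geq3(\theta-k_j)>0$,
\begin{align*}
 2\,Q^{-1}(\dv T,\dv T)
 &=\det B\sum_j\frac{2(\theta-k_j)^2}{3\theta-2k_j}\,k_j^2t_j^2\\
 &\leq\frac23\det B\sum_j(\theta-k_j)\,k_j^2t_j^2
 \leq\frac23\,\theta\,|dt|_\gamma^2\,\det B .
\end{align*}
Theorem~\ref{thm:tensor}, together with \eqref{eq:Gauss-param} and
\eqref{eq:Newton-algebra}, therefore gives
\begin{equation}\label{eq:two-thirds}
 \int_S\theta\left(1+\tfrac23|dt|_\gamma^2\right)dA
 \geq n\,\omega_n^{1/n}|S|^{(n-1)/n}.
\end{equation}
By Lemma~\ref{lem:approximation}, \eqref{eq:two-thirds} holds for every
null convex $S$. Comparing it with \eqref{eq:flux} proves
\eqref{eq:shell-remainder}, and hence \eqref{eq:shell}.

Round spheres in a hyperplane $\{t=\mathrm{const}\}$ give equality.
Suppose conversely that equality holds in \eqref{eq:shell}, and define
$R$ by $|S|=\omega_nR^n$. By \eqref{eq:shell-remainder} and
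\eqref{eq:flux},
\begin{equation}\label{eq:equality}
 \theta\,|dt|_\gamma^2\equiv0,\qquad \int_S\theta\,dA=\frac nR\,|S| .
\end{equation}
For $f\in C^\infty(S)$ and small $|\varepsilon|$, consider the
immersion $F+\varepsilon fL$. It has the same null normal $L$. By
\eqref{eq:eta} and \eqref{eq:Weingarten},
\[
 t_\varepsilon=t-\varepsilon f,\qquad
 \eta_\varepsilon=\eta(I+\varepsilon f\chi),\qquad
 \chi_\varepsilon=\chi(I+\varepsilon f\chi)^{-1}.
\]
In particular it is null convex, and
$0\leq\theta_\varepsilon\leq2\theta$. By the first relation in
\eqref{eq:equality},
$\theta_\varepsilon|dt_\varepsilon|_{\gamma_\varepsilon}^2
=O(\varepsilon^2)$. Moreover,
\begin{align*}
 dA_\varepsilon&=\bigl(1+\varepsilon f\theta+O(\varepsilon^2)\bigr)\,dA,\\
 \theta_\varepsilon\,dA_\varepsilon
 &=\bigl(\theta+\varepsilon f(\theta^2-|\chi|_\gamma^2)
       +O(\varepsilon^2)\bigr)\,dA .
\end{align*}
The difference of the two sides of \eqref{eq:shell} has a minimum at
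$\varepsilon=0$. Using \eqref{eq:flux} to compute its derivative, and
recalling that $f$ is arbitrary, we find
\begin{equation}\label{eq:Euler}
 \theta^2-|\chi|_\gamma^2=\frac{n-1}R\,\theta\qquad\text{on }S.
\end{equation}
Since $|\chi|_\gamma^2\geq\theta^2/n$, at each point either $\theta=0$
or $\theta\geq n/R$. As $S$ is connected and $\int_S\theta\,dA>0$, the
second alternative holds everywhere. Now \eqref{eq:equality} shows that
$t$ is constant and $\theta\equiv n/R$, and \eqref{eq:Euler} gives
$\chi=I/R$. Thus $d(z-R\nu)=0$ by \eqref{eq:Weingarten}. Since $\nu$ is
a diffeomorphism, $S$ is a round sphere of radius $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
If $L$ is multiplied by a positive function, then $\theta_+$ is divided
by the same function. Hence $P$ does not depend on the normalization of
$L$, and neither does null convexity. Theorem~\ref{thm:shell}, applied
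in an arbitrary inertial frame, gives
\[
 -\langle P,\xi\rangle\geq
 \frac12\left(\frac{|S|}{\omega_n}\right)^{(n-1)/n}
\]
for every future unit timelike vector $\xi$. A positive lower bound
independent of $\xi$ is possible only if $P$ is future timelike.
Choosing $\xi$ parallel to $P$ proves the inequality, and the equality
case follows from Theorem~\ref{thm:shell}.
\end{proof}

\section{Principal null hypersurfaces}\label{sec:null}

Throughout this section the hypotheses of Theorem~\ref{thm:null} are in
force. We do not assume $\theta_+\leq0$ until the end.

\subsection{The energy identity}

\begin{lemma}\label{lem:principal}
There is a smooth positive definite symmetric endomorphism field $B$ on
$(S,g)$ such that, with $J=sI+B$,
\begin{equation}\label{eq:explicit-metric}
 \gamma_s=g(J\,\cdot,J\,\cdot),\qquad \chi=J^{-1},\qquad
 dA=\det J\,d\mu .
\end{equation}
Let $T=(\tr B)I-B$. There is a one-form $Y$ on $S$, independent of $s$,
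such that
\begin{equation}\label{eq:explicit-torsion}
                    (\det J)\,\zeta=s\,\dv T+Y .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_0$ denote the endomorphism $\chi$ at $s=0$. A field $X$
tangent to the sections with $[L,X]=0$ is a Jacobi field along each
generator. By \eqref{eq:principal}, its class modulo $L$ has vanishing
second covariant derivative. Modulo $L$, it is thus the parallel
transport of $(I+s\chi_0)X|_{s=0}$, and
\[
 \gamma_s=\gamma_0\bigl((I+s\chi_0)\,\cdot,(I+s\chi_0)\,\cdot\bigr).
\]
By \eqref{eq:asymptotics}, $g=\gamma_0(\chi_0\,\cdot,\chi_0\,\cdot)$,
so $\chi_0$ is invertible. Its eigenvalues are positive because
$\gamma_s$ is nondegenerate for all $s\geq0$. The field $B=\chi_0^{-1}$
is symmetric for $g$ and satisfies \eqref{eq:explicit-metric}.

The trace of \eqref{eq:principal} gives $G(L,L)=0$. By the dominant
energy condition, the vector dual to $G(L,\cdot)$ is causal or zero.
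Being orthogonal to $L$, it is a multiple of $L$. Therefore
\begin{equation}\label{eq:no-flux}
 G(L,X)=0\qquad\text{for all }X\text{ tangent to }\mathcal N.
\end{equation}

Put $j=\det J$. In dimension two, $\Pi=\theta I-\chi$ equals $J/j$. Its
divergence for the metric $\gamma=\gamma_s$ is expressed through the
connection of $g$ by
\[
 j\,(\dv_\gamma\Pi)_c
 =\nabla_a\bigl(j\,\Pi^a{}_c\bigr)
  -\tfrac12\,j\,\Pi^a{}_d\,\gamma^{db}\,\nabla_c\gamma_{ab}.
\]
The first term on the right is $(\dv B)_c$. The second is
$-\frac12\tr\bigl(J^{-1}\nabla_c(J^2)\bigr)=-\nabla_c\tr B$. Hence
\[
 j\,(\dv_\gamma\chi-d\theta)=-j\,\dv_\gamma\Pi=d\tr B-\dv B=\dv T .
\]
Since $\partial_sj=\theta j$, equations \eqref{eq:Codazzi} and
\eqref{eq:no-flux} give $\partial_s(j\zeta)=\dv T$. This proves
\eqref{eq:explicit-torsion}.
\end{proof}

In contrast with Lemma~\ref{lem:Newton}, no relation among the
derivatives of $B$ is available here. The next formula is the
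monotonicity formula of Ludvigsen--Vickers and Bergqvist
\cite{LV,Bergqvist} with its remainder retained; compare
\cite{MarsSoria16}.

\begin{lemma}\label{lem:energy}
The limit \eqref{eq:Bondi} exists, and
\begin{equation}\label{eq:energy}
 16\pi E+\int_S\theta_+\,dA
 =\int_S\tr B\,d\mu
 +\int_0^\infty\!\!\int_{S_s}
   \bigl\{2|\zeta|_\gamma^2+G(L,\uL)\bigr\}\,dA\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $m(s)=8\pi s-\int_{S_s}\theta_+\,dA$. Integrating \eqref{eq:cross}
over $S_s$ and applying Gauss--Bonnet gives
\[
 m'(s)=\int_{S_s}\bigl\{2|\zeta|_\gamma^2+G(L,\uL)\bigr\}\,dA\geq0 .
\]
By \eqref{eq:asymptotics} and \eqref{eq:explicit-metric},
\[
 \theta_+\,dA=\bigl(2s+O(1)\bigr)\,d\mu,\qquad
 \theta=\frac2s-\frac{\tr B}{s^2}+O(s^{-3}).
\]
Thus $m$ is bounded, and so it has a finite limit $m(\infty)$.
Furthermore,
\[
 16\pi-\int_{S_s}\theta\,\theta_+\,dA
 =\frac2s\left(m(s)+\int_S\tr B\,d\mu\right)+O(s^{-2}).
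\]
Since $\sqrt{|S_s|/16\pi}=s/2+O(1)$, the limit \eqref{eq:Bondi} exists
and $16\pi E=m(\infty)+\int_S\tr B\,d\mu$. Writing
$m(\infty)=m(0)+\int_0^\infty m'\,ds$ proves \eqref{eq:energy}.
\end{proof}

\subsection{The torsion estimate}

The one-form $Y$ in \eqref{eq:explicit-torsion} is free data, so we
need a bound that does not involve it.

\begin{lemma}\label{lem:one-dimensional}
For $a,b>0$ and $v,y\in\mathbb R$,
\begin{equation}\label{eq:one-dimensional}
 \int_0^\infty\frac{(sv+y)^2}{(s+a)^3(s+b)}\,ds\geq\frac{v^2}{3a+b}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=s+a$ and $\psi=4ar^{-3}-6a^2r^{-4}$. Then
\[
 \int_0^\infty\psi\,ds=\frac2a-\frac2a=0,\qquad
 \int_0^\infty r\psi\,ds=4-3=1,
\]
and hence $\int_0^\infty(sv+y)\psi\,ds=v$. Next,
$r^3\psi^2=16a^2r^{-3}-48a^3r^{-4}+36a^4r^{-5}$, so that
\[
 \int_0^\infty r^3\psi^2\,ds=8-16+9=1,\qquad
 \int_0^\infty r^4\psi^2\,ds=(16-24+12)a=4a .
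\]
Since $s+b=r+b-a$, we obtain
\[
 \int_0^\infty(s+a)^3(s+b)\,\psi^2\,ds=3a+b .
\]
The Cauchy--Schwarz inequality now gives \eqref{eq:one-dimensional}.
\end{proof}

\begin{proposition}\label{prop:torsion}
Define $\varrho$ by
\begin{equation}\label{eq:varrho}
 8\pi\varrho=\int_S\tr B\,d\mu
 +2\int_0^\infty\!\!\int_{S_s}|\zeta|_\gamma^2\,dA\,ds .
\end{equation}
Then $|S|\leq4\pi\varrho^2$. If equality holds, then $B=\varrho I$ and
$\zeta\equiv0$.
\end{proposition}

\begin{proof}
At a point of $S$, choose a $g$-orthonormal frame in which
$B=\operatorname{diag}(b_1,b_2)$. Then
\[
 T=\operatorname{diag}(b_2,b_1),\qquad
 Q=3(\tr T)g-2T=\operatorname{diag}(3b_1+b_2,\;b_1+3b_2).
\]
Write $V=\dv T$. By Lemma~\ref{lem:principal},
\[
 |\zeta|_\gamma^2\det J
 =\frac{(sV_1+Y_1)^2}{(s+b_1)^3(s+b_2)}
 +\frac{(sV_2+Y_2)^2}{(s+b_2)^3(s+b_1)} .
\]
Applying Lemma~\ref{lem:one-dimensional} to each term, we obtain
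\[
 \int_0^\infty|\zeta|_\gamma^2\det J\,ds
 \geq\frac{V_1^2}{3b_1+b_2}+\frac{V_2^2}{b_1+3b_2}=Q^{-1}(V,V).
\]
Now $(S,g)$ is isometric to $\Sph^2$, while $\tr T=\tr B$ and
$\int_S\det T\,d\mu=|S|$. Theorem~\ref{thm:tensor} with $n=2$ gives
\[
 8\pi\varrho\geq\int_S\bigl\{\tr T+2\,Q^{-1}(V,V)\bigr\}\,d\mu
 \geq\sqrt{16\pi|S|},
\]
which is the asserted inequality. In the case of equality, $T$, and
hence $B$, is a constant multiple of the identity. The constant is
$\varrho$, because $|S|=4\pi\varrho^2$. Then \eqref{eq:varrho} forces
$\zeta\equiv0$.
\end{proof}

\subsection{The Penrose inequality}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
By Lemma~\ref{lem:energy}, the limit $E$ exists and
\begin{equation}\label{eq:energy-varrho}
 16\pi E+\int_S\theta_+\,dA
 =8\pi\varrho+\int_0^\infty\!\!\int_{S_s}G(L,\uL)\,dA\,ds .
\end{equation}
The last term is nonnegative, and $8\pi\varrho\geq\sqrt{16\pi|S|}$ by
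Proposition~\ref{prop:torsion}. This proves \eqref{eq:null-general}.

From now on let $\theta_+\leq0$ on $S$. The inequality in part (1)
follows at once from \eqref{eq:null-general}. If it is an equality,
then \eqref{eq:energy-varrho} shows that $\theta_+=0$ on $S$, that
$G(L,\uL)\equiv0$, and that $\varrho=2E=\sqrt{|S|/4\pi}$.
Proposition~\ref{prop:torsion} gives $\gamma_s=(s+2E)^2g$ and
$\zeta\equiv0$, while \eqref{eq:no-flux} gives $G(L,\cdot)=0$. Equation
\eqref{eq:cross} reduces to
$\partial_s\bigl((s+2E)^2\theta_+\bigr)=2$, which determines
$\theta_+$.

It remains to prove part (2). By \eqref{eq:explicit-metric},
\eqref{eq:varrho}, and Proposition~\ref{prop:torsion},
\[
 |S_s|=4\pi s^2+s\int_S\tr B\,d\mu+|S|\leq4\pi(s+\varrho)^2 .
\]
The Cauchy--Schwarz inequality on $S_s$ then yields
\[
 \int_{S_s}G(L,\uL)\,dA\geq\frac{2(4\pi q)^2}{|S_s|}
 \geq\frac{8\pi q^2}{(s+\varrho)^2}.
\]
Inserting this in \eqref{eq:energy-varrho}, we find
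$2E\geq\varrho+q^2/\varrho$. Consequently $E\geq|q|$ and
$\varrho\leq E+\sqrt{E^2-q^2}$. Since $\sqrt{|S|/4\pi}\leq\varrho$,
this proves \eqref{eq:charged}.
\end{proof}

\end{document}
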